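\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\bX}{\mathbb X}
\newcommand{\bE}{\mathbb E}
\newcommand{\gm}{\mathfrak m}

\title[Sign changes in half-integral weight]{Sign changes for arbitrary cusp forms\\ of half-integral weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Assuming the Generalized Riemann Hypothesis, we show that any cusp form of half-integral weight on $\Gamma_1(N)$ with real Fourier coefficients, other than a combination of unary theta series, has $\gg X$ sign changes among its first $X$ coefficients. This was known on the same hypothesis for certain Hecke eigenforms, while for general forms the best bound was $X^{1-\epsilon}$. We also show that every pattern of three signs occurs on a positive proportion of three-term progressions.
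\end{abstract}

\maketitle

\section{Introduction}

\noindent Knopp, Kohnen and Pribitkin \cite{KKP} showed that if a non-zero cusp form has real Fourier coefficients, then these change sign infinitely often. In integral weight the order of magnitude of the number of sign changes is now known, by work of Matom\"aki and Radziwi{\l}{\l} \cite{MR} for Hecke eigenforms and of Das and Sarkar \cite{DS} in general. Both arguments rest on the multiplicativity of Hecke eigenvalues. In half-integral weight no such structure is available at square-free indices. There the size of the coefficients of an eigenform is governed by central $L$-values, through Waldspurger's theorem, and the signs are expected to behave randomly (see Bruinier and Kohnen \cite{BK}).

Lester and Radziwi{\l}{\l} \cite{LR} proved, on the Generalized Riemann Hypothesis (GRH), that a Hecke eigenform of level $4$ and weight at least $\frac52$ has $\gg X$ sign changes up to $X$. Their result extends to level $4N$, with $N$ odd and square-free, when the Shimura lift is a newform. However, the forms that arise from quadratic forms, eta products and Siegel modular forms are seldom eigenforms. For such forms J\"a\"asaari, Lester and Saha \cite{JLS} obtained $\gg X^{1-\epsilon}$ sign changes, unconditionally, in the plus space of these levels. Das and Sarkar \cite{DS} extended that bound to all levels. The purpose of this paper is to obtain the true order of magnitude, on GRH, for every cusp form of half-integral weight outside the span of the unary theta series.

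Let $k\ge1$ and $4\mid N$, and let
$$
g(z)=\sum_{n\ge1}c(n)\,n^{\frac k2-\frac14}e(nz)
$$
be a cusp form of weight $k+\frac12$ on $\Gamma_1(N)$ with all $c(n)$ real. If $k=1$, suppose that $g$ is orthogonal to the unary theta series. Put
$$
\cD(Q)=\{n\ge1:\ n\text{ square-free},\ n\equiv1\bmod Q\}.
$$
By GRH we mean the Riemann Hypothesis for the $L$-functions of holomorphic newforms. It is needed only for the Dirichlet twists of finitely many newforms. Zero terms are ignored when counting sign changes.

\begin{theorem}\label{thm1}
Assume GRH. Let $t$ and $Q_0$ be positive integers with $c(t)\ne0$. For all large $X$, the sequence $c(tn)$, with $n$ running over $\cD(Q_0)\cap[X,2X]$, has $\gg X$ sign changes. This remains true if one keeps only the terms with
$$
|c(tn)|=(\log X)^{-\frac14}\exp\big(O(\sqrt{\log\log X})\big).
$$
The implied constants depend on $g$, $t$ and $Q_0$.
\end{theorem}

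Unary theta series are supported on finitely many square classes, so adding them to $g$ alters only finitely many of these terms. Thus every cusp form on $\Gamma_1(N)$ with real coefficients that lies outside their span has $\asymp X$ sign changes up to $X$. Inside their span there are only $O(\sqrt X)$ non-zero coefficients. The proof also controls longer patterns of signs, and here the conclusion appears to be new even for eigenforms of level $4$.

\begin{theorem}\label{thm2}
Keep the hypotheses of Theorem \ref{thm1}, and let $\epsilon_0,\epsilon_1,\epsilon_2\in\{\pm1\}$. For large $X$ there are $\gg X^2$ increasing arithmetic progressions $n_0,n_1,n_2$ in $\cD(Q_0)\cap[X,2X]$ with $\epsilon_i\,c(tn_i)>0$ for $i=0,1,2$.
\end{theorem}

We record three consequences of Theorem \ref{thm1}, all on GRH.

First, for every odd $s\ge5$, the first $X$ coefficients of $\prod_{m\ge1}(1-q^m)^s$ change sign $\gg X$ times. To see this, take $g=\eta(24z)^s$ and $t=s$.

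Second, take two positive definite integral quadratic forms in an odd number of variables, lying in the same genus and having different theta series. In the ternary case suppose that they lie in the same spinor genus, so that the difference of the theta series is orthogonal to the unary ones \cite{SP}. Then the difference of their representation numbers changes sign $\gg X$ times up to $X$.

Third, let $F$ be a non-zero Siegel cusp form of degree $2$, full level and even weight, with real coefficients $a_F(T)$. Saha \cite{Sa} attaches to $F$ a cusp form of half-integral weight whose $m$-th coefficient is a sum of values $a_F(T)$ with $T$ of discriminant $-m$. He shows that this coefficient is non-zero for some odd square-free $m=t$. Taking $Q_0=2t$, we find that for a positive proportion of negative fundamental discriminants there is a $T$ of that discriminant with $a_F(T)>0$, and likewise with $a_F(T)<0$. The unconditional count in \cite{JLS} is $X^{1-\epsilon}$.

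The difficulty with a general form is that $c(tn)$ is a sum of several terms, each a square root of a different central $L$-value. Such a sum has no Euler product, and so no evident mollifier. We work instead on a set where one term is much larger than the rest, an idea that goes back to the work of Bombieri and Hejhal \cite{BH} on zeros of sums of $L$-functions. Gun, Kohnen and Soundararajan \cite{GKS} made one term dominate by forcing it to be extremely large, which happens only on a sparse set. We need a set of positive density.

Short sums over primes predict which term should dominate. The prediction can fail when the corresponding $L$-function has a zero very near $\frac12$, and the $1$-level density (as in Heath-Brown \cite{HB}) excludes this only on a set of small density, which might miss the set we want. To show that the two sets meet, we use the technique of Radziwi{\l}{\l} and Soundararajan \cite{RS2} of weighting the $1$-level density by powers of a prime sum, here applied to several prime sums at once. We then mollify the dominant term alone, and detect sign changes in bounded intervals as in \cite{MR,LR}.

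Our theorems are conditional, and they do not give the equidistribution of signs suggested in \cite{BK}. We also mention recent work of Wang \cite{Wa}, who proves unconditionally that a positive proportion of the coefficients of $\eta^s$ are non-zero for each odd $s\ge5$. Non-vanishing alone does not yield sign changes, whose detection here depends on knowing the size of the coefficients.

\section{Notation and the key propositions}

Throughout, GRH is assumed, $X$ tends to infinity, and implied constants may depend on $g$, $t$ and $Q_0$. We write $\chi_n=(\frac n\cdot)$, and we normalize the coefficients of a newform $f$ so that $|\lambda_f(p)|\le2$. The first proposition separates $c(tn)$ into pieces, each attached to a single $L$-function.

\begin{proposition}\label{prop1}
There are a multiple $Q$ of $8Q_0$, an integer $r\ge1$, and for $1\le j\le r$ a newform $f_j$, a constant $\kappa_j>0$, and a cusp form $g_j$ of weight $k+\frac12$ on some $\Gamma_1(N')$ with normalized coefficients $c_j(n)$, such that the following hold. The $f_j$ are distinct, and have weight $2k$, trivial character, root number $1$ and level dividing $Q$. For $n\in\cD(Q)$ the $c_j(n)$ are real, and
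$$
c(tn)=\sum_{j=1}^rc_j(n),\qquad c_j(n)^2=\kappa_jL(\tfrac12,f_j\otimes\chi_n).
$$
Further, $c_1(n)\ll n^\epsilon$ for all $n\equiv1\bmod Q$.
\end{proposition}

Write $\cD=\cD(Q)$ and $\lambda_j=\lambda_{f_j}$, and let $N_j$ be the level of $f_j$. For $n\in\cD$ the character $\chi_n$ is even and equals $1$ at the primes dividing $Q$. Hence $f_j\otimes\chi_n$ has level $N_jn^2$ and root number $1$. Rankin--Selberg theory (see \cite[Chapter 5]{IK}) gives
\begin{equation}\label{RS}
\sum_{p\le z}\frac{\lambda_i(p)\lambda_j(p)\log p}{p}=\mathbf 1_{i=j}\log z+O(1),\qquad
\sum_{p\le z}\frac{\lambda_i(p)\lambda_j(p)}{p}=\mathbf 1_{i=j}\log\log z+O(1).
\end{equation}

Fix a non-zero smooth function $\Phi$ supported in $[1,2]$, with $0\le\Phi\le1$, and put
$$
\langle F\rangle=\sum_{n\in\cD}F(n)\Phi(n/X)\Big/\sum_{n\in\cD}\Phi(n/X).
$$
Let $\vartheta=10^{-4}$. A \emph{short polynomial} is a function
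$$
D(n)=\sum_{\substack{u\le X^\vartheta\\(u,Q)=1}}d(u)\chi_n(u)\qquad\text{with}\qquad\sum_u|d(u)|\le X^\vartheta.
$$

We model $\chi_n$ by a random completely multiplicative function $\bX$ with independent values at the primes. If $p\mid Q$ then $\bX(p)=1$. Otherwise $\bX(p)$ takes each of the values $\pm1$ with probability $p/(2p+2)$, and is $0$ with probability $1/(p+1)$. Let $\bE$ denote expectation, where it is understood that $\chi_n$ is replaced by $\bX$. Let $\bE^*$ denote expectation for the product probability measure obtained by reweighting the law of each $\bX(p)$, for $p\nmid Q$, in proportion to the positive quantity
$$
\Big(1-\frac{\lambda_1(p)\bX(p)}{\sqrt p}+\frac{\bX(p)^2}{p}\Big)^{-1}.
$$

\begin{proposition}\label{prop2}
There is a constant $C_1$ such that, uniformly for short polynomials $D$,
\begin{equation}\label{mean0}
\langle D\rangle=\bE D+O(X^{-\frac14})
\end{equation}
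and
\begin{equation}\label{mean1}
\langle c_1^2D\rangle=C_1\,\bE^*D+o(1).
\end{equation}
\end{proposition}

Next we express the central values through primes and zeros. Let $x=X^\delta$, where the constant $0<\delta\le\vartheta/100$ will be chosen in Section 3. Let $\frac12+i\gamma$ run over the non-trivial zeros of $L(s,f_j\otimes\chi_n)$, with multiplicity, and define
$$
P_j(n)=\sum_{\substack{p\le x\\p\nmid Q}}\frac{\lambda_j(p)\chi_n(p)}{\sqrt p}\,\frac{\log(x/p)}{\log x},\qquad
R_j(n)=1+\sum_{p\mid n}\frac1p+\sum_\gamma\frac1{1+(\gamma\log x)^2}.
$$

\begin{proposition}\label{prop3}
If $n\in\cD\cap[X,2X]$ and $L(\frac12,f_j\otimes\chi_n)\ne0$, then
$$
\log L(\tfrac12,f_j\otimes\chi_n)=P_j(n)-\tfrac12\log\log X+\sum_{|\gamma|\log x\le1}\log(|\gamma|\log x)+O(R_j(n)).
$$
Moreover $\langle R_j\rangle\ll1$. The implied constants may depend on $\delta$.
\end{proposition}

To decide which term dominates, shorter sums are enough. Put $\cL=\log\log X$ and $y=X^{1/\cL}$, and define
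$$
Y=(Y_1,\dots,Y_r),\qquad Y_j(n)=\frac1{\sqrt\cL}\sum_{\substack{p\le y\\p\nmid Q}}\frac{\lambda_j(p)\chi_n(p)}{\sqrt p}.
$$
For a fixed polynomial $U$, both the length of $U(Y)$ and the sum of the absolute values of its coefficients are at most $X^{o(1)}$. Let $\gm$ be the standard Gaussian measure on $\mathbb R^r$.

\begin{proposition}\label{prop4}
For every continuous function $\phi$ on $\mathbb R^r$ of polynomial growth, we have $\langle\phi(Y)\rangle\to\int\phi\,d\gm$. Further, there is an absolute constant $\theta_0>0$ with the following property. Let $\mathcal G$ be the set of $n\in\cD$ for which $L(s,f_1\otimes\chi_n)$ has no zero $\frac12+i\gamma$ with $|\gamma|\le\theta_0/\log X$. Then, for bounded continuous $\phi\ge0$,
$$
\langle\mathbf 1_{\mathcal G}\,\phi(Y)\rangle\ge\frac1{25}\int\phi\,d\gm+o(1).
$$
\end{proposition}

The last proposition supplies the cancellation from which the sign changes come.

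\begin{proposition}\label{prop5}
For each fixed $h\ge1$, and uniformly for short polynomials $D$,
$$
\sum_{n,\,n+h\in\cD}c_1(n)c_1(n+h)D(n)D(n+h)\Phi\Big(\frac nX\Big)\Phi\Big(\frac{n+h}X\Big)=o(X).
$$
\end{proposition}

\section{Deducing the theorems from the propositions}

Fix a continuous function $\phi:\mathbb R^r\to[0,1]$, not identically zero, with compact support in the region
$$
\{(\xi_1,\dots,\xi_r):\ \xi_1\ge\xi_j+1\text{ for }2\le j\le r\},
$$
and put $\beta=\int\phi\,d\gm>0$.

We use a mollifier of the kind constructed in \cite{RS1} and \cite{LR}. Let $x_i=x^{e^{-i}}$, and let $i$ run over the $O(\cL)$ integers $i\ge0$ with $x_i\ge2$. Write $P_1=\sum_iS_i$, where $S_i$ is the contribution of the primes in $(x_{i+1},x_i]$. By \eqref{mean0} and Mertens's estimate, $\langle S_i^2\rangle\le C_0$ for large $X$, where $C_0$ is absolute and in particular independent of $\delta$. Choose an even integer $K\ge10$ so large that, with $K_i=K(i+1)$,
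\begin{equation}\label{Kchoice}
400\,C_0\sum_{i\ge0}K_i^{-2}\le\frac\beta{100},
\end{equation}
and then take $\delta=\vartheta/(10K)$. With $E_J(z)=\sum_{j=0}^Jz^j/j!$, define
$$
M(n)=e^{\cL/4}\prod_iE_{K_i}\big(-\tfrac12S_i(n)\big).
$$
Since $E_J$ is positive on $\mathbb R$ for even $J$, we have $M(n)>0$. The length of the product, and the sum of the absolute values of its coefficients, are at most $\prod_ix_i^{K_i}\le x^{3K}=X^{3\vartheta/10}$. So $MU(Y)$ and $M^2U(Y)^2$ are short polynomials for any fixed polynomial $U$, once $X$ is large.

For real $z$, Taylor's theorem gives
\begin{equation}\label{taylor}
|E_J(z)-e^z|\le\frac{|z|^{J+1}e^{|z|}}{(J+1)!}\le2^{-J}e^{3|z|}.
\end{equation}
Thus $|E_J(z)e^{-z}-1|\le e^{-J/2}$ when $|z|\le J/40$. For larger $|z|$ we have $E_J(z)e^{-z}\le e^{2|z|}\le\exp(80z^2/J)$. It follows that
\begin{equation}\label{Mlower}
M\ge\tfrac12\exp\big(\tfrac14\cL-\tfrac12P_1\big)\qquad\text{if }|S_i|\le K_i/20\text{ for all }i,
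\end{equation}
and that in all cases
\begin{equation}\label{Mupper}
\log M\le\tfrac14\cL-\tfrac12P_1+1+20\sum_iS_i^2/K_i.
\end{equation}

\begin{lemma}\label{lem1}
For every fixed real polynomial $U$ we have $\langle c_1^2M^2U(Y)^2\rangle\ll_U1$.
\end{lemma}

\begin{proof}
By \eqref{mean1} it is enough to bound $\bE^*[M^2U(Y)^2]$. Since $U(Y)^2\ll_U\sum_{j,\pm}e^{\pm Y_j}$, we need only show that $\bE^*[M^2e^{\pm Y_j}]\ll1$. For $p\nmid Q$ we have $\bE^*\bX(p)=\lambda_1(p)/\sqrt p+O(1/p)$ and $\bE^*\bX(p)^2=1+O(1/p)$. Hence, for real $z_p\ll p^{-1/2}$,
\begin{equation}\label{laplace}
\log\bE^*e^{z_p\bX(p)}=\frac12\Big(z_p+\frac{\lambda_1(p)}{\sqrt p}\Big)^2-\frac{\lambda_1(p)^2}{2p}+O(p^{-\frac32}).
\end{equation}

For large $X$ we have $y\le x$. Let $Y_{j,i}$ be the contribution to $Y_j$ of the primes in $(x_{i+1},x_i]$. By \eqref{laplace}, $\bE^*\exp(aS_i\pm Y_{j,i})\asymp1$ uniformly in $i$ and $|a|\le3$. By \eqref{taylor}, $E_J(z)^2\le e^{2z}+3\cdot2^{-J}e^{6|z|}$. Therefore
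$$
\bE^*\big[E_{K_i}(-\tfrac12S_i)^2e^{\pm Y_{j,i}}\big]\le\big(1+O(2^{-K_i})\big)\,\bE^*\exp(-S_i\pm Y_{j,i}),
$$
and by independence $\bE^*[M^2e^{\pm Y_j}]\ll e^{\cL/2}\,\bE^*\exp(-P_1\pm Y_j)$.

Now apply \eqref{laplace} with $z_p$ the coefficient of $\bX(p)$ in $-P_1\pm Y_j$. The first terms on the right of \eqref{laplace} contribute
$$
\ll\sum_{p\le x}\frac1p\Big(\frac{(\log p)^2}{(\log x)^2}+\frac1\cL\Big)\ll1,
$$
and the second terms contribute $-\frac12\cL+O(1)$ by \eqref{RS}. This proves the lemma.
\end{proof}

\begin{lemma}\label{lem2}
We have $\langle|c_1|M\phi(Y)\rangle\gg1$.
\end{lemma}

\begin{proof}
Let $\mathcal G'$ be the set of $n\in\mathcal G\cap[X,2X]$ with $|S_i(n)|\le K_i/20$ for all $i$ and with $R_1(n)\le A$, where $A$ is a large constant. By Chebyshev's inequality and \eqref{Kchoice}, the first condition fails on a set of $\langle\cdot\rangle$-measure at most $\beta/100$. The same holds for the second condition, since $\langle R_1\rangle\ll1$. Proposition \ref{prop4} therefore gives $\langle\mathbf 1_{\mathcal G'}\phi(Y)\rangle\ge\beta/100$ for large $X$.

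Let $n\in\mathcal G'$. Then $L(\frac12,f_1\otimes\chi_n)\ne0$. At most $2A$ zeros satisfy $|\gamma|\log x\le1$, and each of them has $|\gamma|\log x\ge\delta\theta_0$. By Proposition \ref{prop3}, $c_1(n)^2\gg\exp(P_1(n)-\frac12\cL)$. Together with \eqref{Mlower} this gives $|c_1(n)|M(n)\gg1$, as required.
\end{proof}

For a function $F$ on $\mathbb R^r$, put
$$
\nu_F(n)=\mathbf 1_\cD(n)\,c_1(n)M(n)F(Y(n))\Phi(n/X).
$$
After discarding a negligible part of $\nu_\phi$, we obtain a sequence with the same signs as $c(tn)$.

\begin{lemma}\label{lem3}
There is a real sequence $\nu$ supported on $\cD\cap[X,2X]$ with
\begin{equation}\label{nu}
\sum_n|\nu(n)-\nu_\phi(n)|=o(X),\qquad\sum_n|\nu(n)|\gg X,\qquad\sum_n\nu(n)^2\ll X.
\end{equation}
Whenever $\nu(n)\ne0$, the number $c(tn)$ has the sign of $\nu(n)$, and $|c(tn)|=\exp(-\frac14\cL+O(\sqrt\cL))$.
\end{lemma}

\begin{proof}
Each of the quantities $R_j$, $|P_j-\sqrt\cL\,Y_j|$ and $\sum_iS_i^2/K_i$ has mean $O(\log\cL)$. For the second of these, note that \eqref{mean0} gives
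$$
\langle(P_j-\sqrt\cL\,Y_j)^2\rangle\ll1+\sum_{y<p\le x}\frac1p\ll\log\cL.
$$
Let $\mathcal B$ be the set of $n$ for which one of these quantities exceeds $\cL^{1/4}$, so that $\langle\mathbf 1_{\mathcal B}\rangle=o(1)$. The sum of $\log(|\gamma|\log x)$ in Proposition \ref{prop3} is never positive. That proposition and \eqref{Mupper} therefore show that, outside $\mathcal B$,
\begin{equation}\label{sizes}
|c_j|\le\exp\big(\tfrac12\sqrt\cL\,Y_j-\tfrac14\cL+O(\cL^{\frac14})\big),\qquad
M\le\exp\big(\tfrac14\cL-\tfrac12\sqrt\cL\,Y_1+O(\cL^{\frac14})\big).
\end{equation}

Set $\nu(n)=\nu_\phi(n)$ if $n\notin\mathcal B$ and $|\nu_\phi(n)|\ge1/\cL$, and set $\nu(n)=0$ otherwise. By Cauchy's inequality and Lemma \ref{lem1},
$$
\sum_n|\nu(n)-\nu_\phi(n)|\ll\frac X\cL+X\langle c_1^2M^2\rangle^{\frac12}\langle\mathbf 1_{\mathcal B}\rangle^{\frac12}=o(X).
$$
The rest of \eqref{nu} follows from Lemmas \ref{lem1} and \ref{lem2}.

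Suppose that $\nu(n)\ne0$. Then $Y(n)$ lies in the support of $\phi$, so \eqref{sizes} gives $|c_j(n)|M(n)\le e^{-\sqrt\cL/3}$ for $j\ge2$. On the other hand $|c_1(n)|M(n)\ge1/\cL$. Hence $c(tn)=(1+o(1))c_1(n)$, which has the sign of $\nu(n)$. Since $Y(n)$ is bounded, the estimate for $|c(tn)|$ follows from \eqref{sizes} and the inequality $|c_1(n)|\ge1/(\cL M(n))$.
\end{proof}

\begin{lemma}\label{lem4}
For every $\epsilon>0$ there is an integer $H\ge1$ such that, for all large $X$ and all real $\alpha$,
$$
\sum_{a\in\mathbb Z}\Big|\sum_{a<n\le a+H}\nu(n)e(n\alpha)\Big|\le\epsilon HX.
$$
In particular $\sum_n\nu(n)e(n\alpha)=o(X)$, uniformly in $\alpha$.
\end{lemma}

\begin{proof}
Polynomials are dense in $L^2(\gm)$. Given $\epsilon_1>0$, choose a real polynomial $U$ with $\int(\phi-U)^2d\gm\le\epsilon_1^2$. By \eqref{nu}, Lemma \ref{lem1} and Proposition \ref{prop4}, for large $X$,
$$
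\sum_n|\nu(n)-\nu_U(n)|\ll X\langle c_1^2M^2\rangle^{\frac12}\langle(\phi-U)^2(Y)\rangle^{\frac12}+o(X)\ll\epsilon_1X,
$$
with an implied constant independent of $U$. So if $\epsilon_1$ is small enough, replacing $\nu$ by $\nu_U$ changes the sum in the lemma by at most $\epsilon HX/2$.

For fixed $H$, Lemma \ref{lem1} and Proposition \ref{prop5} (with $D=MU(Y)$) give
\begin{align*}
\sum_a\Big|\sum_{a<n\le a+H}\nu_U(n)e(n\alpha)\Big|^2&\le H\sum_n\nu_U(n)^2+2H\sum_{1\le h<H}\Big|\sum_n\nu_U(n)\nu_U(n+h)\Big|\\
&=O_U(HX)+o(X).
\end{align*}
Only $O(X)$ values of $a$ occur. By Cauchy's inequality the contribution of $\nu_U$ is $O_U(\sqrt H\,X)$ for large $X$, and this is below $\epsilon HX/2$ if $H$ is large. The last assertion follows because each $n$ lies in exactly $H$ of the intervals.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Put $s(a)=\sum_{a<n\le a+H}|\nu(n)|$. By \eqref{nu} there is a constant $b>0$ such that, for any $H$,
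$$
\sum_as(a)\ge bHX,\qquad\sum_as(a)^2\ll H^2X.
$$
Take $H$ from Lemma \ref{lem4} with $\epsilon=b/2$. Call $a$ \emph{good} if $\nu$ takes both signs on $(a,a+H]$. If $a$ is not good then $s(a)=|\sum_{a<n\le a+H}\nu(n)|$. Hence the good $a$ contribute at least $bHX/2$ to $\sum_as(a)$, and by Cauchy's inequality there are $\gg X$ of them. Restricting $a$ to a suitable class modulo $H$, we obtain $\gg X$ disjoint intervals on each of which $\nu$ takes both signs. Since $\cD\subset\cD(Q_0)$, the theorem follows from Lemma \ref{lem3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $w(\xi)=\max(0,\min(\xi,1-\xi))$. For sequences $F_0,F_1,F_2$ supported in $[X,2X]$, put
$$
\mathcal T(F_0,F_1,F_2)=\sum_{n,h}w(h/X)F_0(n)F_1(n+h)F_2(n+2h).
$$
Without the weight $w$, this equals $\int_0^1\widehat F_0(\alpha)\widehat F_1(-2\alpha)\widehat F_2(\alpha)\,d\alpha$. The weight may be removed by Fourier inversion, since $\widehat w$ is integrable, at the cost of multiplying $F_0$ and $F_1$ by linear phases. By Lemma \ref{lem4} and Parseval's identity, $\mathcal T=o(X^2)$ whenever one argument is $\nu$ and the other two are bounded by $1$.

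By \eqref{nu}, the set $\mathcal A=\{n:|\nu(n)|\ge\theta\}$ has $\gg X$ elements for some fixed $\theta>0$. By Varnavides's form of Roth's theorem \cite{Va}, a subset of $[X,2X]$ with $\gg X$ elements contains $\gg X^2$ three-term progressions. Thus
\begin{equation}\label{roth}
\mathcal T(\mathbf 1_{\mathcal A_0},\mathbf 1_{\mathcal A_1},\mathbf 1_{\mathcal A_2})\gg X^2
\end{equation}
when $\mathcal A_0=\mathcal A_1=\mathcal A_2=\mathcal A$.

We now change the three sets one at a time. Suppose that \eqref{roth} holds and that $\mathcal A_i=\mathcal A$. Putting $|\nu|$ in the $i$-th place gives $\gg X^2$, while putting $\nu$ there gives $o(X^2)$. So putting $\max(\epsilon_i\nu,0)$ there gives $\gg X^2$. By \eqref{nu}, the terms with $|\nu|<\theta'$ or $|\nu|>1/\theta'$ contribute $O(\theta'X^2)$. For a small fixed $\theta'>0$, it follows that \eqref{roth} still holds when $\mathcal A_i$ is replaced by $\{n:\epsilon_i\nu(n)\ge\theta'\}$. After three such steps, Lemma \ref{lem3} completes the proof.
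\end{proof}

\section{Proof of Proposition \ref{prop1}}

Let $4\mid N'$, and let $f$ be a newform of weight $2k$ and trivial character whose level divides a power of $N'$. We say that $F\in S_{k+1/2}(N',\chi)$ \emph{belongs to} $f$ if
$$
F|T(p^2)=\chi(p)\Big(\frac{-1}p\Big)^k\lambda_f(p)p^{k-\frac12}F\qquad\text{for all }p\nmid N'.
$$
Let $\cS(N')$ be the set of positive square-free integers coprime to $N'$ that are squares in $\mathbb Q_p$ for every $p\mid N'$. We need three facts from the theory of Shimura \cite{Sh} and Waldspurger \cite{W1,W2}; see also \cite[\S\S3--4]{BM}.

\begin{itemize}
\item[(i)] A cusp form of weight $k+\frac12$ on $\Gamma_1(N')$ that is orthogonal to the unary theta series is a sum of forms, each lying in some $S_{k+1/2}(N',\chi)$ and belonging to some $f$.

\item[(ii)] If $F$ belongs to $f$, then there is a constant $\kappa\ge0$ such that the normalized coefficients of $F$ satisfy $|c_F(n)|^2=\kappa L(\frac12,f\otimes\chi_n)$ for all $n\in\cS(N')$.

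\item[(iii)] Suppose that $F\in S_{k+1/2}(N',\chi)$ and $F'\in S_{k+1/2}(N',\chi')$ belong to the same $f$, and that each has a non-zero coefficient with index in $\cS(N')$. Then $\chi'=\chi\psi^2$ for some character $\psi$ modulo $2N'$.
\end{itemize}

Fact (i) is the Shimura correspondence, and (ii) is Waldspurger's formula (\cite[Corollaire 2]{W1}, \cite[\S4]{BM}). Since (iii) is usually stated adelically, we give the translation.

The adelic lifts of $F$ and $F'$ lie in a single near equivalence class of cuspidal representations of the metaplectic group. Let $p\mid N'$. Among the local components at $p$ of the members of this class, at most one has a Whittaker model for a given additive character (\cite{W2}, \cite[\S3]{BM}). A non-zero coefficient whose index is a square in $\mathbb Q_p$ produces such a model for the standard character. So $F$ and $F'$ have non-zero projections to irreducible representations with the same component at $p$. A fixed preimage of $-1\in SL_2(\mathbb Z_p)$ is central, and it acts on the lift of $F$ by $\chi_p(-1)$ times a factor independent of $F$, where $\chi_p$ is the $p$-component of $\chi$. Hence $\chi_p(-1)=\chi'_p(-1)$. Finally, an even character modulo $p^e$ is the square of a character modulo $p^e$ if $p$ is odd, and modulo $2^{e+1}$ if $p=2$. This gives (iii).

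Now put $N_0=8tNQ_0$ and $\cS=\cS(N_0)$, and let
$$
G(z)=\sum_{n\ge1}c(tn)\,n^{\frac k2-\frac14}e(nz).
$$
Write $\chi_t$ for the character of $\mathbb Q(\sqrt t)$. Passing to every $t$-th coefficient maps $S_{k+1/2}(N_0,\chi)$ to $S_{k+1/2}(N_0,\chi\chi_t)$, and commutes with $T(p^2)$ for $p\nmid N_0$ (see \cite[\S3]{SS}). It therefore takes a form belonging to $f$ to one belonging to the newform attached to $f\otimes\chi_t$. Applying (i) to $g$, we obtain a decomposition
$$
G=\sum_{f,\chi}G_{f,\chi},
$$
where $G_{f,\chi}\in S_{k+1/2}(N_0,\chi)$ belongs to $f$. The decomposition is unique, by strong multiplicity one. Conjugating the coefficients takes the eigenspace labelled $(f,\chi)$ to the one labelled $(f,\overline\chi)$. Since $G$ has real coefficients, so does each $G_f=\sum_\chi G_{f,\chi}$.

Let $Q$ be a power of $N_0$ divisible by $2N_0$ and by the levels of all the $f$ that occur, so that $\cD(Q)\subset\cS$. Let $f_1,\dots,f_r$ be those $f$ for which $G_f$ has a non-zero coefficient with index in $\cD(Q)$. There is at least one, because $1\in\cD(Q)$ and $c(t)\ne0$.

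Fix $j$, and consider the characters $\chi$ for which $G_{f_j,\chi}$ has a non-zero coefficient with index in $\cS$. Let $\chi^*$ be one of them. By (iii), each of them satisfies $\chi^*=\chi\psi_\chi^2$ with $\psi_\chi$ a character modulo $2N_0$. Twisting the coefficients by $\psi_\chi$ multiplies the character by $\psi_\chi^2$ and the eigenvalue of $T(p^2)$ by $\psi_\chi(p)^2$. Thus the sum over these $\chi$,
$$
g_j=\sum_\chi G_{f_j,\chi}\otimes\psi_\chi,
$$
lies in $S_{k+1/2}(4N_0^3,\chi^*)$ and belongs to $f_j$. On $\cD(Q)$ every $\psi_\chi$ equals $1$, so there $g_j$ has the same coefficients as $G_{f_j}$. These are real and not all zero. Hence (ii) gives the stated formula with $\kappa_j>0$. It also shows that $L(\frac12,f_j\otimes\chi_n)\ne0$ for some $n\in\cD(Q)$. This twist has the same root number as $f_j$, which must therefore be $1$.

Lastly, let $n\equiv1\bmod Q$, and write $n=ds^2$ with $d$ square-free. Then $d\in\cS$ and $(s,Q)=1$. The Hecke recursion and Deligne's bound give $c_1(ds^2)\ll s^\epsilon|c_1(d)|$. By (ii) and the Lindel\"of bound, which follows from GRH, $c_1(d)\ll d^\epsilon$.

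\section{Proof of Proposition \ref{prop2}}

Put $d_Q=Q^{-1}\prod_{p\nmid Q}(1-p^{-2})$. For $(u,Q)=1$, the expectation $\bE\bX(u)$ equals $\prod_{p\mid u}p/(p+1)$ if $u$ is a square, and vanishes otherwise. Detecting square-free $n$ by $\sum_{a^2\mid n}\mu(a)$, and splitting $n/a^2$ into classes modulo $uQ$, we find that
\begin{equation}\label{orth}
\sum_{n\in\cD}\chi_n(u)\Phi(n/X)=d_QX\,\bE\bX(u)\int\Phi(\xi)\,d\xi+O(u\sqrt X).
\end{equation}
This proves \eqref{mean0}. For longer sums we use Poisson summation, as in \cite{So1}, \cite{HB} and \cite{RS2}. Define $\Lambda_j$ by $-\frac{L'}L(s,f_j)=\sum_m\Lambda_j(m)m^{-s}$.

\begin{lemma}\label{lem5}
Let $b$ be either $\lambda_1$ or $\Lambda_1$. Let $\frac12\le B\le X^2$, and let $u\le X$ be coprime to $Q$. Let $V$ be smooth and supported in $[1,2]^2$, with each partial derivative bounded in terms of its order. Then
$$
\sum_m\frac{b(m)}{\sqrt m}\Big(\sum_{n\in\cD}\chi_n(mu)V\Big(\frac mB,\frac nX\Big)-d_QX\,\bE\bX(mu)\int V\Big(\frac mB,\xi\Big)d\xi\Big)\ll uX^{\frac12+\epsilon}B^{\frac14}.
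$$
\end{lemma}

\begin{proof}
It suffices to treat the terms with $(m,Q)=1$. Indeed, for $b=\Lambda_1$ the other terms are handled as in \eqref{orth}. For $b=\lambda_1$ we factor out the part $m_0$ of $m$ composed of primes dividing $Q$, and use $\chi_n(m_0)=1$ and $\sum_{m_0}|\lambda_1(m_0)|m_0^{-1/2}\ll1$.

Let $\psi$ be a Dirichlet character of modulus $X^{O(1)}$, and let $W$ be smooth and supported in $[1,2]$, with bounded derivatives. Since twists of $L(s,f_1)$ are entire, GRH gives
\begin{equation}\label{grh}
\sum_m\frac{b(m)\psi(m)}{\sqrt m}W(m/B)\ll X^\epsilon.
\end{equation}
Insert $\sum_{a^2\mid n}\mu(a)$, and put $A=X^{1/2}B^{-1/4}$. Applying \eqref{grh} for each $n$, we see that the terms $a>A$ contribute $O(X^{1+\epsilon}/A)$, which is acceptable.

Now let $a\le A$. We may suppose that $(a,muQ)=1$. Poisson summation turns the sum over $n/a^2$ into
\begin{equation}\label{poisson}
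\frac X{a^2Qmu}\Big(\frac Q{mu}\Big)\sum_{v\in\mathbb Z}e\Big(\frac{v\,\overline{a^2mu}}Q\Big)\tau_v(mu)\,\widehat V\Big(\frac mB,\frac{vX}{a^2Qmu}\Big).
\end{equation}
Here $\widehat V$ is the Fourier transform in the second variable, and $\tau_v(l)=\sum_{z\bmod l}(\frac zl)e(vz/l)$. The sum $\tau_0(l)$ equals Euler's function of $l$ if $l$ is a square, and vanishes otherwise. So the terms $v=0$, once the sum over $a$ is extended to infinity, give exactly the subtracted main term. The extension costs $O(X^{1+\epsilon}/A)$.

By the decay of $\widehat V$, it remains to consider $0<|v|\le a^2uBX^{\epsilon-1}$. For odd $l$ write $\tau_v(l)=\varepsilon_lG_v(l)$, where $\varepsilon_l$ is $1$ or $i$ according as $l\equiv1$ or $3\bmod4$. By \cite[Lemma 2.3]{So1}, $G_v$ is multiplicative, and for $p\nmid v$ we have $G_v(p)=(\frac vp)\sqrt p$ and $G_v(p^j)=0$ for $j\ge2$. Trivially $|G_v(l)|\le l$. The remaining arithmetic factors in \eqref{poisson} depend only on $m$ modulo $Q$, and we expand them in characters $\psi$ modulo $Q$. We claim that, with $W$ as above,
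\begin{equation}\label{claim}
\sum_{(m,a)=1}\frac{b(m)\psi(m)G_v(mu)}{m^{3/2}}W(m/B)\ll uB^{-\frac12}X^\epsilon.
\end{equation}
Granting this, the terms $v\ne0$ contribute
$$
\ll X^\epsilon\sum_{a\le A}\frac X{a^2u}\cdot\frac{a^2uB}X\cdot\frac u{\sqrt B}\ll uX^{\frac12+\epsilon}B^{\frac14},
$$
as required.

To prove \eqref{claim} for $b=\Lambda_1$, bound the powers of primes dividing $uv$ trivially. Among the other $m$ only primes $p$ survive, and for them $G_v(pu)=(\frac vp)\sqrt p\,G_v(u)$. We may then apply \eqref{grh}, in which the higher prime powers contribute $O(X^\epsilon)$.

For $b=\lambda_1$, consider the Euler product
$$
\sum_{(m,a)=1}\frac{\lambda_1(m)\psi(m)G_v(mu)}{m^{1/2+s}}
$$
in the region $\operatorname{Re}s\ge\frac12+\epsilon$. At $p\nmid auvQ$, its factor is that of $L(s,f_1\otimes\psi(\frac v\cdot))$ multiplied by $1+O(p^{-1-2\epsilon})$. At any other prime its factor is $O_\epsilon(p^e)$, where $p^e\,\|\,u$. By the Lindel\"of bound, the series continues holomorphically to this region and is $\ll u(X(1+|s|))^\epsilon$ there. Mellin inversion now gives \eqref{claim}.
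\end{proof}

We turn to \eqref{mean1}. For $n\in\cD$ the approximate functional equation reads
$$
L(\tfrac12,f_1\otimes\chi_n)=2\sum_m\frac{\lambda_1(m)\chi_n(m)}{\sqrt m}\cdot\frac1{2\pi i}\int_{(2)}\frac{\Gamma(k+s)}{\Gamma(k)}\Big(\frac{\sqrt{N_1}\,n}{2\pi m}\Big)^s\frac{ds}s,
$$
and the terms $m>X^{1+\epsilon}$ are negligible. Let $u\le X^\vartheta$ be coprime to $Q$. A smooth partition of unity and Lemma \ref{lem5} show that $\sum_{n\in\cD}L(\frac12,f_1\otimes\chi_n)\chi_n(u)\Phi(n/X)$ equals
$$
2d_QX\int\Phi(\xi)\,\frac1{2\pi i}\int_{(2)}\frac{\Gamma(k+s)}{\Gamma(k)}\Big(\frac{\sqrt{N_1}\,\xi X}{2\pi}\Big)^sF_u(s)\frac{ds}s\,d\xi+O(uX^{\frac34+\epsilon}),
$$
where, writing $u=\prod_pp^{e_p}$,
$$
F_u(s)=\prod_p\bE\Big[\bX(p)^{e_p}\sum_{j\ge0}\frac{\lambda_1(p^j)\bX(p)^j}{p^{j(1/2+s)}}\Big].
$$

Let $\operatorname{Re}s\ge-\frac15$. At $p\nmid uQ$ the factor is $1+\lambda_1(p^2)p^{-1-2s}+O(p^{-6/5})$, and at the other primes it is bounded. So $F_u(s)$ is the entire function $L(1+2s,\operatorname{sym}^2f_1)$ times a holomorphic function of size $O(u^\epsilon)$. Move the contour to $\operatorname{Re}s=-\frac15$. By the definition of $\bE^*$, the residue at $s=0$ is $F_u(0)=F_1(0)\,\bE^*\bX(u)$. Thus
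$$
\langle c_1(n)^2\chi_n(u)\rangle=2\kappa_1F_1(0)\,\bE^*\bX(u)+O(uX^{-\frac15}),
$$
and \eqref{mean1} follows on summing over $u$.

\section{Proof of Proposition \ref{prop3}}

The argument goes back to Selberg. We follow \cite[Lemma 1]{So2} and \cite[Proposition 1]{RS2}, keeping the smoothing in the prime sum and the sign of the contribution of the nearby zeros. Write $L(s)=L(s,f_j\otimes\chi_n)$, which under our hypotheses is positive for real $s\ge\frac12$. For $\sigma\ge\frac12$, evaluate
$$
\frac1{2\pi i}\int_{(2)}-\frac{L'}L(\sigma+w)\,x^w\frac{dw}{w^2}
$$
both termwise and by residues. This gives
$$
-\frac{L'}L(\sigma)=\sum_{m\le x}\frac{\Lambda_j(m)\chi_n(m)}{m^\sigma}\frac{\log(x/m)}{\log x}+\frac1{\log x}\Big(\frac{L'}L\Big)'(\sigma)+\frac1{\log x}\sum_\gamma\frac{x^{\frac12+i\gamma-\sigma}}{(\frac12+i\gamma-\sigma)^2}+O(x^{-\sigma}).
$$
The functional equation gives $\frac{L'}L(\frac12)=-\log n+O(1)\ll\log x$. Integrating over $\sigma\ge\frac12$ and taking real parts, we obtain
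$$
\log L(\tfrac12)=\sum_{2\le m\le x}\frac{\Lambda_j(m)\chi_n(m)}{\sqrt m\log m}\frac{\log(x/m)}{\log x}+\sum_\gamma\omega(\gamma\log x)+O(1),
$$
where
$$
\omega(v)=\operatorname{Re}\int_0^\infty\frac{e^{iv-\xi}}{(iv-\xi)^2}\,d\xi.
$$

In the sum over $m$, the primes give $P_j(n)+O(1)$, and the cubes and higher powers give $O(1)$. For $p\nmid Q$ we have $\Lambda_j(p^2)=(\lambda_j(p)^2-2)\log p$. By \eqref{RS}, the squares therefore give $-\frac12\log\log X+O(1+\sum_{p\mid n}1/p)$.

For $|v|\ge1$ we have $\omega(v)\ll v^{-2}$. For $0<|v|\le1$ the range $\xi\ge1$ contributes $O(1)$. In the range $\xi\le1$ we use $e^z/z^2=z^{-2}+z^{-1}+O(1)$ with $z=iv-\xi$. This gives
$$
\omega(v)=\operatorname{Re}\Big(\frac1{iv-1}-\frac1{iv}\Big)-\int_0^1\frac{\xi\,d\xi}{\xi^2+v^2}+O(1)=\log|v|+O(1),
$$
and the formula for $\log L(\frac12)$ follows.

To bound $\langle R_j\rangle$ we use the explicit formula (see \cite[\S5.5]{IK}). Let $\Psi$ be even, with $\Psi(\xi)\ll(1+\xi^2)^{-1}$ and with $\widehat\Psi$ supported in $[-1,1]$. For $T\ge1$ and $n\in\cD\cap[X,2X]$,
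\begin{equation}\label{explicit}
\sum_\gamma\Psi\Big(\frac{\gamma T}{2\pi}\Big)=\frac{2\widehat\Psi(0)\log X+O(1)}T-\frac2T\sum_m\frac{\Lambda_j(m)\chi_n(m)}{\sqrt m}\widehat\Psi\Big(\frac{\log m}T\Big).
\end{equation}
Take $T=\log x$, and let $\Psi$ be the convolution of $(\sin\pi\xi/\pi\xi)^2$ with $(1+\xi^2)^{-1}$, so that $\Psi(\xi)\asymp(1+\xi^2)^{-1}$. The powers of primes dividing $Q$ contribute $O(1)$ to the sum over $m$. The rest of that sum is a short polynomial, whose mean is $O(T)$ by \eqref{mean0}. Hence the sum over zeros in $R_j$ has mean $O(1)$. So does $\sum_{p\mid n}1/p$, because $\sum_pp^{-2}$ converges.

\section{Proof of Proposition \ref{prop4}}

In the random model, $Y$ is a sum of independent vectors of mean zero, the one indexed by $p$ having size $O((p\cL)^{-1/2})$. By \eqref{RS} the covariance matrix tends to the identity. Hence $\bE e^{a\cdot Y}\to e^{|a|^2/2}$ for every $a\in\mathbb R^r$, and all moments of $Y$ tend to those of $\gm$. By \eqref{mean0}, $\langle U(Y)\rangle\to\int U\,d\gm$ for each polynomial $U$. The method of moments gives the first assertion.

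For the second, we weight these moments by the low-lying zeros, as in \cite{RS2}. Choose a real, even, smooth function $\psi_0$ supported in $[-\frac12,\frac12]$, with $\int\psi_0=1$ and $\int\psi_0^2\le1.01$. Put $\Psi=(\widehat{\psi_0})^2$. Then $\Psi\ge0$, $\Psi(0)=1$ and $\widehat\Psi(0)\le1.01$, and $\widehat\Psi$ is smooth and supported in $[-1,1]$. Take $j=1$ and $T=\frac32\log X$ in \eqref{explicit}, and call the left side $Z(n)$. Then $Z(n)\ge0$, and
$$
Z(n)=\tfrac43\widehat\Psi(0)-\Sigma(n)+O\Big(\frac1{\log X}\Big),\qquad
\Sigma(n)=\frac2T\sum_m\frac{\Lambda_1(m)\chi_n(m)}{\sqrt m}\widehat\Psi\Big(\frac{\log m}T\Big).
$$

Let $U$ be a fixed polynomial. Only $m\le X^{3/2}$ occur in $\Sigma$, so Lemma \ref{lem5} gives
$$
\langle\Sigma\,U(Y)\rangle=\bE[\Sigma\,U(Y)]+O(X^{-\frac18+\epsilon}).
$$
In the model, the part of $\Sigma$ coming from powers of primes $p\le y$ has mean square $\ll(\log y/T)^2=o(1)$. By Cauchy's inequality it contributes $o(1)$. The remaining part is independent of $Y$. By \eqref{RS} and partial summation, its mean is
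$$
\frac2T\sum_{p>y}\frac{(\lambda_1(p)^2-2)\log p}{p+1}\widehat\Psi\Big(\frac{2\log p}T\Big)+o(1)=-\int_0^\infty\widehat\Psi(\xi)\,d\xi+o(1)=-\frac12+o(1).
$$
Therefore
$$
\langle Z\,U(Y)\rangle\to z_0\int U\,d\gm,\qquad\text{where}\qquad z_0=\tfrac43\widehat\Psi(0)+\tfrac12<1.9.
$$
Since $Z\ge0$, the method of moments applies again, and gives $\langle Z\phi(Y)\rangle\to z_0\int\phi\,d\gm$ for bounded continuous $\phi$.

Choose $\theta_0$ so that $\Psi(\xi)\ge0.99$ for $|\xi|\le\theta_0$. The zeros of $L(s,f_1\otimes\chi_n)$ are symmetric under $\gamma\mapsto-\gamma$, and a zero at $\frac12$ has even order. So if $n\notin\mathcal G$, at least two zeros have $|\gamma|T/(2\pi)\le\theta_0$, and $Z(n)\ge1.98$. Thus $\mathbf 1_{\mathcal G}\ge1-Z/1.98$. Since $1-1.9/1.98>\frac1{25}$, the proposition follows.

\section{Proof of Proposition \ref{prop5}}

We need a shifted convolution estimate in arbitrary level, with polynomial dependence on a periodic twist. For level $4$, such an estimate is part of \cite{LR}. Any power saving will do here, and we obtain one by Margulis's thickening argument.

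\begin{lemma}\label{lem6}
Let $h\ge1$ be fixed, and let $\varpi:\mathbb Z\to\mathbb C$ have period $q$ and satisfy $|\varpi|\le1$. Then
$$
\sum_nc_1(n)\overline{c_1(n+h)}\,\varpi(n)\Phi\Big(\frac nX\Big)\Phi\Big(\frac{n+h}X\Big)\ll q^3X^{\frac{24}{25}}.
$$
\end{lemma}

\begin{proof}
By Fourier expansion, it suffices to prove the bound $q^2X^{24/25}$ when $\varpi(n)=e(ln/q)$ with $l\in\mathbb Z$. Let $G=SL_2(\mathbb R)$, with a fixed Haar measure, and put
$$
\mathsf n(\xi)=\begin{pmatrix}1&\xi\\0&1\end{pmatrix},\qquad\mathsf a(v)=\begin{pmatrix}\sqrt v&0\\0&1/\sqrt v\end{pmatrix}.
$$
These one-parameter groups lift uniquely to the double cover of $G$. All derivatives below are taken with respect to left-invariant vector fields.

Let $\tilde g$ be the lift of $g_1$ to the double cover, so that
$$
\tilde g(\mathsf n(\xi)\mathsf a(v))=\sqrt v\sum_nc_1(n)(nv)^{\frac k2-\frac14}e^{-2\pi nv}e(n\xi).
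$$
As $g_1$ is a cusp form, $\tilde g$ and all its derivatives are bounded. Let $\rho$ be the Schwartz function with
$$
\int\rho(\xi)e(w\xi)\,d\xi=\Phi(w)w^{\frac14-\frac k2}e^{2\pi w},
$$
and put $\tilde g_\Phi(\sigma)=\int\tilde g(\sigma\mathsf n(\xi))\rho(\xi)\,d\xi$. The adjoint action of $\mathsf n(\xi)$ is polynomial in $\xi$, so $\tilde g_\Phi$ and its derivatives are again bounded. Also
$$
\tilde g_\Phi(\mathsf n(\xi)\mathsf a(v))=\sqrt v\sum_nc_1(n)\Phi(nv)e(n\xi).
$$

The function
$$
F(\sigma)=\tilde g_\Phi(\mathsf n(l/q)\sigma)\,\overline{\tilde g_\Phi(\sigma)}
$$
descends to $G$. If $g_1$ has level $N'$, then $g_1(z+l/q)$ is a cusp form on $\Gamma=\Gamma_1(N'q^2)$, so $F$ is left $\Gamma$-invariant. Both $F$ and its derivatives are bounded independently of $l$ and $q$. With $v=1/X$, the sum to be estimated equals $XI$, where
$$
I=\int_0^1F(\mathsf n(\xi)\mathsf a(v))e(h\xi)\,d\xi.
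$$

Selberg's bound $\frac3{16}$ for the first eigenvalue \cite{Se} implies the following decay of matrix coefficients (see \cite[\S9.1]{Ve}). Let $\|\cdot\|$ be the sum of the $L^2(\Gamma\backslash G)$ norms of the derivatives of order at most $2$. If $\Theta$ is smooth and has integral zero on $\Gamma\backslash G$, then
\begin{equation}\label{mixing}
\int_{\Gamma\backslash G}\Theta(\sigma)F(\sigma\mathsf a(v))\,d\sigma\ll v^{\frac15}\|\Theta\|\,\|F\|\qquad(0<v\le1),
\end{equation}
uniformly over congruence subgroups $\Gamma$. Our $\Gamma$ has index $O(q^4)$, so $\|F\|\ll q^2$.

Fix a smooth compactly supported $w_0$ with $\sum_{j\in\mathbb Z}w_0(\xi+j)=1$. Then $\int w_0(\xi)e(h\xi)\,d\xi=0$. Let $\mathsf B$ be the group of lower triangular matrices in $G$ with positive diagonal. In the coordinates $\sigma=\mathsf n(\xi)\mathsf b$, Haar measure is $d\xi\,d\mathsf b$, with $d\mathsf b$ a right Haar measure on $\mathsf B$. For small $\Delta>0$, let $\rho_\Delta\ge0$ be a smooth function on $\mathsf B$ of integral $1$, supported within $\Delta$ of the identity, whose derivatives of order at most $2$ are $O(\Delta^{-4})$. Define
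$$
\Theta_0(\mathsf n(\xi)\mathsf b)=w_0(\xi)e(h\xi)\rho_\Delta(\mathsf b),\qquad\Theta(\sigma)=\sum_{\tau\in\Gamma}\Theta_0(\tau\sigma),
$$
where $\Theta_0$ is extended by zero. Then $\Theta$ has integral zero. Since $\Theta_0$ is supported in a fixed compact set and $\Gamma\subset SL_2(\mathbb Z)$, only $O(1)$ terms are non-zero at any point. Hence $\|\Theta\|\ll\Delta^{-4}$.

After unfolding, the left side of \eqref{mixing} becomes
$$
\iint w_0(\xi)e(h\xi)\rho_\Delta(\mathsf b)F(\mathsf n(\xi)\,\mathsf b\,\mathsf a(v))\,d\xi\,d\mathsf b.
$$
The map $\mathsf b\mapsto\mathsf a(v)^{-1}\mathsf b\,\mathsf a(v)$ fixes the diagonal and multiplies the lower left entry by $v\le1$. So $F(\mathsf n(\xi)\,\mathsf b\,\mathsf a(v))=F(\mathsf n(\xi)\mathsf a(v))+O(\Delta)$, and the double integral is $I+O(\Delta)$. We conclude that $I\ll\Delta+q^2v^{1/5}\Delta^{-4}$, and we take $\Delta=v^{1/25}$.
\end{proof}

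To deduce the proposition, replace $c_1(n+h)$ by its complex conjugate, as we may since $c_1$ is real on $\cD$. Detect the square-freeness of $n$ and $n+h$ by $\sum_{a_1^2\mid n}\mu(a_1)$ and $\sum_{a_2^2\mid n+h}\mu(a_2)$. We have $|D|\le X^\vartheta$, and $c_1(n)\ll n^\epsilon$ for $n\equiv1\bmod Q$. Hence the terms with $\max(a_1,a_2)>X^{3\vartheta}$ contribute $O(X^{1-\vartheta+\epsilon})$.

In the remaining terms, expand $D(n)$ and $D(n+h)$. We obtain a linear combination of sums of the kind in Lemma \ref{lem6}, with
$$
\varpi(n)=\mathbf 1_{n\equiv n+h\equiv1\bmod Q}\,\mathbf 1_{a_1^2\mid n}\,\mathbf 1_{a_2^2\mid n+h}\Big(\frac n{u_1}\Big)\Big(\frac{n+h}{u_2}\Big).
$$
Each period is at most $QX^{14\vartheta}$, and the absolute values of the coefficients add up to at most $X^{8\vartheta}$. The total is $\ll X^{24/25+50\vartheta}$, which is $o(X)$ because $\vartheta=10^{-4}$. This proves Proposition \ref{prop5}.

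\begin{thebibliography}{99}

\bibitem{BM} E.~M. Baruch and Z.~Mao, \emph{Central value of automorphic $L$-functions}, Geom. Funct. Anal. \textbf{17} (2007), 333--384.

\bibitem{BH} E.~Bombieri and D.~A. Hejhal, \emph{On the distribution of zeros of linear combinations of Euler products}, Duke Math. J. \textbf{80} (1995), 821--862.

\bibitem{BK} J.~H. Bruinier and W.~Kohnen, \emph{Sign changes of coefficients of half integral weight modular forms}, in Modular forms on Schiermonnikoog, Cambridge Univ. Press, 2008, 57--65.

\bibitem{DS} S.~Das and A.~Sarkar, \emph{Statistics of fundamental Fourier coefficients of cusp forms}, arXiv:2611.30687.

\bibitem{GKS} S.~Gun, W.~Kohnen and K.~Soundararajan, \emph{Large Fourier coefficients of half-integer weight modular forms}, Amer. J. Math. \textbf{146} (2024).

\bibitem{HB} D.~R. Heath-Brown, \emph{The average analytic rank of elliptic curves}, Duke Math. J. \textbf{122} (2004), 591--623.

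\bibitem{IK} H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory}, Amer. Math. Soc. Colloq. Publ. 53, 2004.

\bibitem{JLS} J.~J\"a\"asaari, S.~Lester and A.~Saha, \emph{On fundamental Fourier coefficients of Siegel cusp forms of degree $2$}, J. Inst. Math. Jussieu \textbf{22} (2023), 1819--1869.

\bibitem{KKP} M.~Knopp, W.~Kohnen and W.~Pribitkin, \emph{On the signs of Fourier coefficients of cusp forms}, Ramanujan J. \textbf{7} (2003), 269--277.

\bibitem{LR} S.~Lester and M.~Radziwi{\l}{\l}, \emph{Signs of Fourier coefficients of half-integral weight modular forms}, Math. Ann. \textbf{379} (2021), 1553--1604.

\bibitem{MR} K.~Matom\"aki and M.~Radziwi{\l}{\l}, \emph{Sign changes of Hecke eigenvalues}, Geom. Funct. Anal. \textbf{25} (2015), 1937--1955.

\bibitem{RS1} M.~Radziwi{\l}{\l} and K.~Soundararajan, \emph{Moments and distribution of central $L$-values of quadratic twists of elliptic curves}, Invent. Math. \textbf{202} (2015), 1029--1068.

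\bibitem{RS2} M.~Radziwi{\l}{\l} and K.~Soundararajan, \emph{Conditional lower bounds on the distribution of central values in families of $L$-functions}, Acta Arith. \textbf{214} (2024), 481--497.

\bibitem{Sa} A.~Saha, \emph{Siegel cusp forms of degree $2$ are determined by their fundamental Fourier coefficients}, Math. Ann. \textbf{355} (2013), 363--380.

\bibitem{SP} R.~Schulze-Pillot, \emph{Thetareihen positiv definiter quadratischer Formen}, Invent. Math. \textbf{75} (1984), 283--299.

\bibitem{Se} A.~Selberg, \emph{On the estimation of Fourier coefficients of modular forms}, Proc. Sympos. Pure Math. VIII, Amer. Math. Soc., 1965, 1--15.

\bibitem{SS} J.-P. Serre and H.~M. Stark, \emph{Modular forms of weight $1/2$}, in Modular functions of one variable VI, Lecture Notes in Math. 627, Springer, 1977, 27--67.

\bibitem{Sh} G.~Shimura, \emph{On modular forms of half integral weight}, Ann. of Math. \textbf{97} (1973), 440--481.

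\bibitem{So1} K.~Soundararajan, \emph{Nonvanishing of quadratic Dirichlet $L$-functions at $s=\frac12$}, Ann. of Math. \textbf{152} (2000), 447--488.

\bibitem{So2} K.~Soundararajan, \emph{Moments of the Riemann zeta function}, Ann. of Math. \textbf{170} (2009), 981--993.

\bibitem{Va} P.~Varnavides, \emph{On certain sets of positive density}, J. London Math. Soc. \textbf{34} (1959), 358--360.

\bibitem{Ve} A.~Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. \textbf{172} (2010), 989--1094.

\bibitem{W1} J.-L. Waldspurger, \emph{Sur les coefficients de Fourier des formes modulaires de poids demi-entier}, J. Math. Pures Appl. \textbf{60} (1981), 375--484.

\bibitem{W2} J.-L. Waldspurger, \emph{Correspondances de Shimura et quaternions}, Forum Math. \textbf{3} (1991), 219--307.

\bibitem{Wa} L.~Wang, \emph{Lacunarity of eta powers and simultaneous nonvanishing of quadratic twists}, arXiv:2612.24994.

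\end{thebibliography}

\end{document}
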